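# A short proof of localization for continuous Anderson models with singular potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a self-contained proof of the Germinet–Klein theorem on localization at the bottom of the spectrum for continuous Anderson Hamiltonians with an arbitrary non-degenerate, compactly supported single-site distribution. The main step counts the solutions of $H\psi=E\psi$ in a ball that decay towards its boundary. As the ball grows through a good region this number cannot increase, and resampling one site shows that it drops with probability bounded below. The resulting Wegner estimate is strong enough for the classical energy-interval multiscale analysis. It also improves the polynomial probability bounds of the original theorem to stretched-exponential ones.

## 1. Introduction

On $L^2(\mathbb R^d)$, $d\ge1$, let
$$H_\omega=-\Delta+V_{\rm per}+V_\omega,\qquad V_\omega=\sum_{\zeta\in\mathbb Z^d}\omega_\zeta u_\zeta,\qquad u_\zeta=u(\cdot-\zeta).$$
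Here $V_{\rm per}$ is bounded and $q\mathbb Z^d$-periodic, with $q\in\mathbb N$. The function $u\ge0$ is bounded, compactly supported, and bounded away from zero near the origin. The $\omega_\zeta$ are i.i.d., and their law $\mu$ has bounded support and is not a point mass.

Let $E_{\inf}$ be the bottom of the almost sure spectrum, and let $\Lambda_L(x)$ be the open cube of side $L$ centred at $x$. The integrated density of states is
$$\mathcal N(E)=q^{-d}\,\mathbb E\operatorname{tr}\big(1_{\Lambda_q(0)}1_{(-\infty,E]}(H_\omega)1_{\Lambda_q(0)}\big).$$

Write $\|\psi\|_S=\|\psi\|_{L^2(S)}$ and $\langle x\rangle=(1+|x|_\infty^2)^{1/2}$. Given $\nu>d/2$, consider
$$\sup_\psi\ \frac{\|\psi\|_S}{\|\langle\cdot-x\rangle^{-\nu}\psi\|},$$
where $\psi$ runs over the nonzero distributional solutions of $H_\omega\psi=E\psi$ with finite denominator, and $\sup\emptyset=0$. We call this quantity $W_{\omega,x}(E)$ when $S=\Lambda_1(x)$, and $W_{\omega,x,L}(E)$ when $S=\Lambda_{2L+1}(x)\setminus\overline{\Lambda_{L-1}(x)}$.

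**Theorem.** *There are $E_0>E_{\inf}$, $M>0$, $C_0<\infty$ and $\xi=\xi(d)>0$ with the following properties.*

**(A)** *For $E_{\inf}\le E_1<E_2\le E_0$,*
$$\mathcal N(E_2)-\mathcal N(E_1)\le C_0\exp\big(-|\log(E_2-E_1)|^{\xi}\big).$$

**(B)** *Fix $\nu>d/2$. For all sufficiently large $L$ and all $x_0\in\mathbb R^d$ there is an event $\mathcal U_{L,x_0}$, depending only on the $\omega_\zeta$ with $\zeta\in\Lambda_{1001L/500}(x_0)$, such that $\mathbb P(\mathcal U_{L,x_0})\ge1-e^{-L^\xi}$. On this event, for every $E\in[E_{\inf},E_0]$,*
$$W_{\omega,x_0}(E)\le e^{-ML}\quad\text{or}\quad W_{\omega,x_0,L}(E)\le e^{-ML},$$
*and $W_{\omega,x_0}(E)\,W_{\omega,x_0,L}(E)\le e^{-ML/2}$.*

### Previous results

Bourgain and Kenig [BK], building on [B], proved Anderson localization near $E_{\inf}$ for Bernoulli $\mu$.

The best previous result for general $\mu$ and $d$ is Theorem 1.2 of Germinet and Klein [GK]. It is the statement above with the following weaker bounds, for any $\tilde p<3/8$ and certain $\vartheta<1/2$:

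- the modulus of continuity in (A) is $|\log(E_2-E_1)|^{-\tilde pd}$;
- the probability in (B) is $1-L^{-\tilde pd}$;
- $L^\vartheta$ replaces $L$ in the first alternative and in the product bound.

Our theorem therefore contains theirs. Anderson localization, dynamical localization and the other statements of [GK, Corollary 1.4] are deduced from (B) in [GK, §7], and we do not repeat that deduction.

I know of no simpler proof of their theorem. The later lattice results [DS, LZ, RZ, LLZ] keep the Bourgain–Kenig framework. For $d=1$, transfer matrix methods are also available [DSS].

### What is new

The proof in [GK] carries a supply of "free sites" through the induction. It uses a hierarchy of intermediate scales to count resonant eigenvalues, and then applies Sperner's lemma. This gives probabilities $L^{-pd}$ with $p<3/8$, which are too weak for an energy-interval multiscale analysis. Part (B) then requires a percolation argument, an energy bootstrap and a second spectral reduction. Part (A) uses a modified Helffer–Sjöstrand formula.

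We use none of these steps. The new ingredient is Lemma 6, which gives a Wegner estimate with stretched-exponential probability (Proposition 7). One standard induction then yields both (A) and (B). To my knowledge the improved bounds are also new for singular $\mu$ and $d\ge2$.

We quote no result from [BK] or [GK]. The unique continuation estimates and the initial-scale estimate are proved below. The only analytic inputs are textbook facts: interior elliptic regularity, Poincaré's inequality, positivity of the periodic ground state, the Weyl bound on the number of Dirichlet eigenvalues, and domination of $e^{-H_\omega}$ by a multiple of the free heat kernel.

Several ideas are borrowed.

- Proving the Wegner estimate inside the induction, using unique continuation, is due to [BK].
- Removing resonances with one influential site per annulus is due to Imbrie [I], for lattice potentials taking many values. Liu, Shi and Zhang [LSZ] developed this into a martingale argument for a hierarchical Bernoulli model. Both works use iterated Schur complements, which we replace by a dimension count.
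- The induction follows [FS, FMSS, vDK].
- The weight $|x|^{4/3}$ is Meshkov's [Me], and the duality argument in Lemma 2(a) is classical [H].

## 2. Conventions and unique continuation

We make an affine change of the $\omega_\zeta$, absorb a periodic term into $V_{\rm per}$, and subtract a constant. We may then assume
$$\{0,1\}\subset\operatorname{supp}\mu\subset[0,1],\qquad \inf\sigma(-\Delta+V_{\rm per})=0,\qquad u_-1_{B(0,\delta)}\le u\le u_+1_{B(0,r_0)},$$
with $u_->0$, $0<\delta\le1$ and $r_0\ge\sqrt d$. Then $E_{\inf}=0$. Indeed $H_\omega\ge0$, and on any compact set $V_\omega$ is arbitrarily small with positive probability. Put
$$\gamma=\mu([0,\tfrac13])\,\mu([\tfrac23,1])>0.$$

Throughout, $\omega\in[0,1]^{\mathbb Z^d}$ and $E\in[0,1]$. We write $P=P_\omega=H_\omega-E$, regarded as a differential expression. Fix $K\ge2$ with $|V_{\rm per}+V_\omega-E|\le K$. Constants $C,c>0$ depend only on $d,V_{\rm per},u,\mu$. Balls are open and Euclidean, $S^t$ is the open $t$-neighbourhood of $S$, and $Q_x=x+[-\frac12,\frac12)^d$. Functions are real until §7.

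For open $\Omega$, let $\mathcal H(\Omega)=\{\psi\in L^2(\Omega):\Delta\psi\in L^2(\Omega)\}\subset H^2_{\rm loc}(\Omega)$. A *solution in $\Omega$* is a $\psi\in\mathcal H(\Omega)$ with $P\psi=0$. No boundary condition is imposed.

If $\mathfrak p$ is the quadratic form of $P$ and $\chi$ is Lipschitz with compact support in $\Omega$, integration by parts gives
$$\mathfrak p(\chi\psi)=\langle\chi^2\psi,P\psi\rangle+\|\psi\nabla\chi\|^2.\tag{1}$$
This implies Caccioppoli's inequality $\|\nabla\psi\|_S\le C_t(\|\psi\|_{S^t}+\|P\psi\|_{S^t})$. Hence, for a smooth cutoff $\chi$ with first and second derivatives bounded by $C$,
$$\|P(\chi\psi)-\chi P\psi\|\le C(\|\psi\|_Z+\|P\psi\|_Z),\tag{2}$$
where $Z$ is a neighbourhood of $\operatorname{supp}\nabla\chi$ of fixed width.

**Lemma 1 (Carleman estimate).** *Let $a\in\{-1,4/3\}$, $\tau>0$, $\phi=\tau|x|^a$ and $w=|x|e^\phi$. Let $f\in H^2$ have compact support in $\mathbb R^d\setminus\{0\}$. If $\phi\ge1$ and $\phi^3\ge K^2|x|^4$ on that support, then $\|wf\|\le\|wPf\|$.*

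*Proof.* First let $f$ be smooth. Write $x=e^t\theta$ with $|\theta|=1$, and put $g=e^\phi|x|^{(d-2)/2}f$. Let $\mathcal A=-\Delta_\theta+(d-2)^2/4$, where $\Delta_\theta=0$ if $d=1$. With primes denoting $t$-derivatives,
$$\|w\Delta f\|^2=\iint\big|(g''+\phi'^2g-\mathcal Ag)-(2\phi'g'+\phi''g)\big|^2\,dt\,d\theta.$$
Keep only the cross term and integrate by parts. The part containing $\mathcal A$ is a total $t$-derivative, so
$$\|w\Delta f\|^2\ge\iint4\phi''g'^2+(4\phi'^2\phi''-\phi'''')g^2\ \ge\ a^4\int(4\phi^3-\phi)|x|^{-4}w^2f^2\,dx.$$
By density, the resulting inequality holds for $f\in H^2$. Under our hypotheses it gives
$$\sqrt3K\|wf\|\le\|w\Delta f\|\le K\|wf\|+\|wPf\|,$$
and $(\sqrt3-1)K\ge1$. ∎

**Lemma 2.** *Let $B(\rho)$ denote balls of radius $\rho$ with a common centre.*

**(a)** *If $\rho\ge1$ and $f\in H^2$ has compact support in $B(\rho)$, then $\|f\|\le e^{C\rho^{4/3}}\|Pf\|$. For every $g\in L^2(B(\rho))$ there is $v\in\mathcal H(B(\rho))$ with $Pv=g$ and $\|v\|\le e^{C\rho^{4/3}}\|g\|$.*

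**(b)** *If $\rho\ge6$, $1\le t\le\rho/2$, and $\psi$ is a solution in $B(\rho+3)$, then*
$$\|\psi\|_{B(\rho)\setminus B(\rho-t)}\le e^{Ct\rho^{1/3}}\|\psi\|_{B(\rho+3)\setminus B(\rho)}.$$

**(c)** *If $\rho\ge C$, $\sigma\ge\rho^2$, and $\psi$ is a solution in $B(4\rho)$, then*
$$\|\psi\|_{B(\rho)}\le e^{C\rho\sigma}\|\psi\|_{B(\delta)}+e^{-\sigma}\|\psi\|_{B(4\rho)}.$$

*Proof.* (a) Place the origin at distance $2\rho$ from the centre, and use Lemma 1 with $a=4/3$ and $\tau=K^{2/3}$. This gives the first claim. It follows that the functional $Pf\mapsto\langle g,f\rangle$, $f\in C_c^\infty(B(\rho))$, is well defined and has norm at most $e^{C\rho^{4/3}}\|g\|$. The Riesz representation theorem gives $v$.

In (b) and (c) we place the origin at the centre.

(b) Applying (a) and (2) to a cutoff of $\psi$ gives $\|\psi\|_{B(3)}\le C\|\psi\|_{B(6)\setminus B(3)}$. Now take $\chi=1$ on $\{2\le|x|\le\rho+1\}$, supported in $\{1\le|x|\le\rho+2\}$. Lemma 1 with $a=4/3$ and $\tau\ge K^{2/3}$, together with (2), gives
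$$\|w\psi\|_{B(\rho)\setminus B(3)}\le Cw(2)\|\psi\|_{B(3)}+Cw(\rho+2)\|\psi\|_{B(\rho+3)\setminus B(\rho)},$$
with $C$ independent of $\tau$. The first term on the right is at most $Cw(2)/w(3)$ times the left side, so it is absorbed once $\tau$ is a large constant. Finally, $w(\rho+2)/w(\rho-t)\le e^{Ct\rho^{1/3}}$.

(c) Take $\chi=1$ on $\{\delta/2\le|x|\le2\rho\}$, supported in $\{\delta/4\le|x|\le3\rho\}$. Use Lemma 1 with $a=-1$ and $\tau=4\rho\sigma$. It applies because $\phi\ge\sigma\ge\rho^2$ on the support, and it gives
$$\tfrac\delta2e^{4\sigma}\|\psi\|_{B(\rho)\setminus B(\delta/2)}\le Ce^{16\rho\sigma/\delta}\|\psi\|_{B(\delta)}+C\rho e^{2\sigma}\|\psi\|_{B(4\rho)}.$$
The claim follows. ∎

## 3. Good points and the initial scale

For a large integer $L_0$, put
$$\alpha=60d,\qquad L_{k+1}=L_k^\alpha,\qquad p_k=\exp(-L_k^{1/\alpha}),\qquad m=L_0^{-1/4},\qquad E_0=m^2,\qquad I=[0,E_0].$$
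Let $m_0=2m$ and $m_{k+1}=m_k-L_k^{-1/2}$, so that $m\le m_k\le1$. We assume throughout that $L_0$ is sufficiently large, independently of $k$. The constants $C,c$ do not depend on $L_0$.

**Definition.** A point $x\in\mathbb Z^d$ is *$(k,E)$-good* if
$$\|\psi\|_{Q_x}\le e^{\sqrt{L_k}}\|P\psi\|_{B(x,L_k)}+e^{-m_kL_k}\|\psi\|_{B(x,L_k)}\quad\text{for all }\psi\in\mathcal H(B(x,L_k)).\tag{3}$$
Otherwise it is *bad*. A set $S\subset\mathbb R^d$ is good if every $x\in\mathbb Z^d$ with $Q_x\cap S\ne\emptyset$ is good.

Condition (3) depends only on the $\omega_\zeta$ with $\zeta\in B(x,L_k+r_0)$. It is closed in $(\omega,E)$, so the events below that involve "some $E$" or "all $E$" are Borel.

Write
$$\ell=L_k,\qquad A=e^{2\sqrt\ell},\qquad \varepsilon=e^{-m\ell/2}.$$
Since $m\ell\ge\ell^{3/4}$, a factor $e^{-cm\ell}$ beats every fixed power of $A$ and of $\ell$. Summing (3) in squares over the cubes meeting $S$ gives
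$$\|\psi\|_S\le A\|P\psi\|_{S^{2\ell}}+\varepsilon\|\psi\|_{S^{2\ell}}\qquad\text{if $S$ is good.}\tag{4}$$
Iterating this $\lfloor t/2\ell\rfloor$ times gives
$$\|\psi\|_S\le2A\|P\psi\|_{S^t}+e^{-mt/8}\|\psi\|_{S^t}\qquad\text{if $t\ge2\ell$ and $S^t$ is good.}\tag{5}$$

We shall prove the following statement for all $k$.

> **(H$_k$)** For $x\in\mathbb Z^d$ and $E\in I$, we have $\mathbb P(x\text{ is }(k,E)\text{-bad})\le p_k$. For $x,y\in\mathbb Z^d$ with $|x-y|\ge10L_k$,
> $$\mathbb P\big(x\text{ and }y\text{ are both }(k,E)\text{-bad for some }E\in I\big)\le p_k.$$

Call $x\in\mathbb Z^d$ *positive* if $H_\omega\ge20m^2$ as a form on $H^1_0(B(x,L_0))$.

**Lemma 3.** *A point $x$ is positive with probability at least $1-p_0$. A positive point is $(0,E)$-good for all $E\in I$, so (H$_0$) holds. Moreover, if $x$ is positive, $E\in I$, $\eta\in\mathcal H(B(x,L_0))$, and $P\eta$ vanishes outside $B(x,r_0)$, then*
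$$\langle\eta,P\eta\rangle\ge-e^{-mL_0}\|\eta\|^2_{B(x,L_0)}.\tag{6}$$

*Proof.* Cover $B(x,L_0)$ by at most $CL_0^d$ cubes from a grid of side $s=\lceil L_0^{1/(4d+8)}\rceil$. Note that $s^d\ge L_0^{1/12}$. Outside an event of probability at most $CL_0^de^{-cs^d}\le p_0$, each of these cubes $Q$ contains a ball $B(\zeta,\delta)$ with $\omega_\zeta\ge2/3$. If $\bar g$ is the mean of $g$ on $Q$, Poincaré's inequality then gives
$$\|g\|_Q^2\le Cs^d\big(\|g-\bar g\|_Q^2+\|g\|^2_{B(\zeta,\delta)}\big)\le Cs^{d+2}\int_Q\big(|\nabla g|^2+V_\omega g^2\big).$$
Let $\varphi$ be the periodic ground state, so $(-\Delta+V_{\rm per})\varphi=0$ and $c\le\varphi\le C$. For $f=\varphi g\in H^1_0(B(x,L_0))$, the form of $H_\omega$ at $f$ equals
$$\int\varphi^2\big(|\nabla g|^2+V_\omega g^2\big)\ge cs^{-d-2}\|f\|^2\ge cm\|f\|^2\ge20m^2\|f\|^2.$$

Now let $x$ be positive and $E\in I$. Put
$$\chi(z)=e^{-3m(|z-x|-r_0)_+}\min\{1,(L_0-1-|z-x|)_+\}.$$
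Then $\chi=1$ on $B(x,r_0)\supset Q_x$, and $|\nabla\chi|^2\le18m^2\chi^2+Ce^{-6mL_0}$. For any $\eta\in\mathcal H(B(x,L_0))$ we have $\mathfrak p(\chi\eta)\ge19m^2\|\chi\eta\|^2$, so (1) gives
$$m^2\|\chi\eta\|^2\le\langle\chi^2\eta,P\eta\rangle+Ce^{-6mL_0}\|\eta\|^2.$$
This implies (6). It also implies $\|\chi\eta\|\le m^{-2}\|P\eta\|+Cm^{-1}e^{-3mL_0}\|\eta\|$, which gives (3) for $k=0$. ∎

At most sites, the approximate positivity (6) persists to scale $\ell=L_k$. Fix $E\in I$. Call $\zeta\in\mathbb Z^d$ *stable* if it is positive and $B(\zeta,L_{j+1})$ is $(j,E)$-good for all $0\le j<k$. This event depends only on the sites in $B(\zeta,2\ell)$.

**Lemma 4.** *Assume (H$_j$) for $j<k$. Then $\mathbb P(\zeta\text{ is not stable})\le\gamma/2$. If $\zeta$ is stable, $\eta\in\mathcal H(B(\zeta,\ell))$, and $P\eta$ vanishes outside $B(\zeta,r_0)$, then*
$$\langle\eta,P\eta\rangle\ge-\big(L_0^{-1}\|P\eta\|+e^{-m\ell/10}\|\eta\|_{B(\zeta,\ell)}\big)^2.$$

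*Proof.* The probability is at most $p_0+C\sum_{j\ge0}L_{j+1}^dp_j$, which tends to $0$ as $L_0\to\infty$.

Put $t_j=e^{-mL_j/10}\|\eta\|_{B(\zeta,L_j)}$. For $j<k$, apply (5) at scale $j$ with $S=B(\zeta,L_j)$ and $t=L_{j+1}-L_j$. This gives
$$t_j\le2e^{2\sqrt{L_j}-mL_j/10}\|P\eta\|+t_{j+1}.$$
Hence $t_0\le L_0^{-1}\|P\eta\|+t_k$. By (6), $\langle\eta,P\eta\rangle\ge-t_0^2$. ∎

## 4. Counting decaying solutions

In §§4–6 we fix $k$ and assume (H$_0$), …, (H$_k$). "Good" means $(k,E)$-good, with $E\in I$. We write $\ell=L_k$ and $L=L_{k+1}=\ell^{60d}$, and set
$$N=\ell^{d+2},\quad J=\ell^{d+3},\quad h=\ell^{d+9},\quad r=3\ell Jh,\quad R=Nr=3\ell^{3d+15},\quad D=\ell^{4d+21}.$$
We will allow $N$ bad points and surround them by $J$ blocks of $h$ layers each, inside balls of radius at most $R$. Resonances will have width $e^{-D}$. Note that $R^{4/3}\le CD/\ell$.

For a ball $B=B(y,\rho)$ with $\rho>4\ell$, define its two outermost layers by
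$$\operatorname{out}B=B\setminus B(y,\rho-2\ell),\qquad \operatorname{in}B=B(y,\rho-2\ell)\setminus B(y,\rho-4\ell).$$

**Definition.** A solution $\psi$ in $B$ is *decaying* if $\|\psi\|_{\operatorname{out}B}<\|\psi\|_{\operatorname{in}B}$. A *decaying space* is a finite-dimensional space of solutions whose nonzero elements are all decaying. Let $n(B)$ be the supremum of the dimensions of decaying spaces in $B$.

The sets $\{\omega:n(B)\ge j\}$ are open, so $n(B)$ is measurable. Indeed, after a small change of $\omega$, Lemma 2(a) corrects a basis of a decaying space to nearby solutions, and the form $\|\cdot\|^2_{\operatorname{in}B}-\|\cdot\|^2_{\operatorname{out}B}$ stays positive definite.

Given $y$ and $\rho\ge100\ell$, we write
$$B_i=B(y,\rho+2\ell i),\qquad S_i=B_i\setminus B_{i-1},\qquad\|\psi\|_i=\|\psi\|_{S_i}.$$

**Lemma 5.**

**(a)** *If $i\ge0$, $S_i$ is good, and $\psi$ is a decaying solution in $B_{i+1}$, then $0<\|\psi\|_i\le2\varepsilon\|\psi\|_{i-1}$. Hence restriction maps each decaying space in $B_{i+1}$ injectively onto a decaying space in $B_i$, and $n(B_{i+1})\le n(B_i)$.*

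**(b)** *If $S_{-1}$ is good and $B_0$ contains at most $N$ bad points, then $n(B_0)\le CN$.*

*Proof.* (a) We have $\|\psi\|_{i+1}<\|\psi\|_i$. So (4) gives $\|\psi\|_i\le\varepsilon(\|\psi\|_{i-1}+2\|\psi\|_i)$, and the claim follows.

(b) Let $Z$ be the union of the cubes $Q_x$ that meet $B_{-1}$ and have $x$ bad. The set $G=B_{-1}\setminus Z$ is good and contains $S_{-1}$. For $\psi$ in a decaying space in $B_0$, (4) gives
$$\|\psi\|_{B_0}\le\|\psi\|_Z+2\|\psi\|_G\le\|\psi\|_Z+2\varepsilon\|\psi\|_{B_0}.$$
Thus $\|\psi\|_{B_0}\le2\|\psi\|_Z$. Caccioppoli's inequality then gives $\|\nabla\psi\|_Z\le C_1\|\psi\|_Z$.

Fix an integer $j>C_1$, and cut $Z$ into at most $j^dN$ cubes of side $1/j$. If $\psi$ has mean zero on each of them, Poincaré's inequality gives $\|\psi\|_Z\le j^{-1}\|\nabla\psi\|_Z$, so $\psi=0$. Hence the space has dimension at most $j^dN$. ∎

The next lemma is the heart of the proof.

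**Lemma 6.** *Let $100\ell\le\rho\le R$. Let $\mathcal S$ be the event that $S_0,\dots,S_{h-1}$ are good and $1\le n(B_h)=n(B_0)<\infty$. Then $\mathcal S$ depends only on the sites in $B_{h+1}$, and*
$$\mathbb P\big(\mathcal S\mid\omega_\zeta:\zeta\in B_1\big)\le1-\gamma/4.$$

*Proof.* The first claim is immediate from the definitions.

Freeze the $\omega_\zeta$ with $\zeta\in B_1$. All configurations below have these frozen values. This fixes the potential on $B_0$, and hence the number $n=n(B_0)$. We may assume that some such configuration lies in $\mathcal S$.

For each $\omega\in\mathcal S$, choose an $n$-dimensional decaying space $X_\omega$ in $B_h$. By Lemma 5(a), its restriction to $B_0$ is a decaying space of the maximal dimension $n$. The same lemma shows that every nonzero $\psi\in X_\omega$ satisfies $\|\psi\|_1>0$ and
$$\|\psi\|_{B_h\setminus B_0}\le2\|\psi\|_1,\qquad\|\psi\|_h\le(2\varepsilon)^{h-2}\|\psi\|_1\le e^{-h}\|\psi\|_1.\tag{7}$$

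**Step 1: matching solutions for two configurations.** Let $\omega,\omega'\in\mathcal S$. Put $U=V_{\omega'}-V_\omega$ and $T=S_{-1}\cup\dots\cup S_h$. We claim that each $\psi\in X_\omega$ has a *partner* $\psi'\in X_{\omega'}$ such that $\eta=\psi'-\psi$ satisfies
$$\|\eta\|_T\le4A\min\{\|U\psi\|_T,\|U\psi'\|_T\}+4e^{-h}\|\psi\|_1.\tag{8}$$

First we choose $\psi'$ so that $\|\eta\|_{-1}\le\|\eta\|_0$. If $\psi|_{B_0}\in X_{\omega'}|_{B_0}$, we can make $\eta$ vanish on $B_0$. Otherwise $X_{\omega'}|_{B_0}+\mathbb R\psi|_{B_0}$ is an $(n+1)$-dimensional space of solutions in $B_0$, so it contains a nonzero element that is not decaying. That element is not in $X_{\omega'}|_{B_0}$, so a multiple of it has the form $(\psi'-\psi)|_{B_0}$.

The set $T'=S_0\cup\dots\cup S_{h-1}$ is good for both configurations, and
$$P_{\omega'}\eta=-U\psi,\qquad P_\omega\eta=-U\psi'.$$
Let $F$ be the minimum in (8). By (4) and (7),
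$$\|\eta\|_T\le2\|\eta\|_{T'}+\|\eta\|_h\le2AF+2\varepsilon\|\eta\|_T+e^{-h}\big(2\|\psi\|_1+\|\eta\|_T\big).$$
This proves (8). Since $U=0$ on $B_0$, (7) and (8) also give
$$\|\eta\|_T+\|\psi'\|_1\le CA\|\psi\|_1.\tag{9}$$

**Step 2: one site is influential for all of $\mathcal S$.** We claim that there is $\zeta\in\mathbb Z^d$, with $B(\zeta,2\ell)\subset B_4\setminus B_1$, such that
$$\text{for every }\omega\in\mathcal S\text{ there is }\psi\in X_\omega\text{ with }\|\psi\|_1=1\text{ and }\|u_\zeta\psi\|\ge e^{-h/4}.\tag{10}$$

Fix one configuration $\omega^*\in\mathcal S$ and one $\psi^*\in X_{\omega^*}$ with $\|\psi^*\|_1=1$. Some cube $Q_x$ meeting $S_1$ has $\|\psi^*\|_{Q_x}\ge R^{-d}$. Choose a lattice point $\zeta$ within $\sqrt d$ of the middle sphere of $S_3$, with $|\zeta-x|\le6\ell$.

Given $\omega\in\mathcal S$, let $\psi\in X_\omega$ be the partner of $\psi^*$, and put $\eta=\psi-\psi^*$. By (9), $\|\eta\|_T+\|\psi\|_1\le CA$. The point $x$ is good for $\omega^*$, and $|P_{\omega^*}\eta|\le C|\psi|$. Since $B(x,\ell)\subset T$, (3) gives
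$$R^{-d}\le\|\psi\|_{Q_x}+\|\eta\|_{Q_x}\le CA\|\psi\|_{B(x,\ell)}+CA\varepsilon.$$
Thus $\|\psi\|_{B(x,\ell)}\ge cR^{-d}A^{-1}$. In particular $\psi\ne0$. After rescaling so that $\|\psi\|_1=1$, we have
$$\|\psi\|_{B(\zeta,7\ell)}\ge cR^{-d}A^{-2}\ge e^{-\ell}.$$

On the other hand, (7) and Lemma 2(b) with $t=28\ell$ give
$$\|\psi\|_{B(\zeta,28\ell)}\le2+e^{C\ell R^{1/3}}\le e^{C\ell^{d+6}}.$$
Apply Lemma 2(c) with centre $\zeta$, radius $7\ell$ and $\sigma=\ell^{d+7}$. It yields $\|\psi\|_{B(\zeta,\delta)}\ge e^{-C\ell^{d+8}}$. Since $h=\ell^{d+9}$, this proves (10).

**Step 3: raising $\omega_\zeta$ leads out of $\mathcal S$.** Suppose that $\omega,\omega'\in\mathcal S$ differ only at $\zeta$, that $\omega'_\zeta-\omega_\zeta\ge1/3$, and that $\zeta$ is stable for $\omega$. We derive a contradiction by estimating $\langle\psi,U\psi'\rangle$ in two ways.

Here $U=(\omega'_\zeta-\omega_\zeta)u_\zeta\ge0$, $\psi$ is given by (10), and $\psi'\in X_{\omega'}$ is its partner. Put $\eta=\psi'-\psi$ and $b=\langle\psi',U\psi'\rangle^{1/2}$. Then $\|U\psi'\|\le Cb$, so (8) gives $\|\eta\|_T\le CAb+4e^{-h}$. Therefore
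$$e^{-h/4}\le\|u_\zeta\psi\|\le3\|U\psi'\|+C\|\eta\|_T\le CAb+Ce^{-h}.$$
It follows that $b\ge e^{-h/2}$, and then that $\|\eta\|_T\le CAb$. Since $P_\omega\eta=-U\psi'$, Lemma 4 gives
$$\langle\psi,U\psi'\rangle=b^2+\langle\eta,P_\omega\eta\rangle\ge b^2-\big(CL_0^{-1}+CAe^{-m\ell/10}\big)^2b^2\ge\tfrac12e^{-h}.$$

Next take a cutoff $\chi\in C_c^\infty(B_h)$ that equals $1$ on $B_{h-1}$, with $\nabla\chi$ supported in the middle of $S_h$. Then
$$0=\langle\psi',P_{\omega'}(\chi\psi)\rangle=\langle\psi',U\psi\rangle+\langle\psi',P_\omega(\chi\psi)\rangle.$$
The function $P_\omega(\chi\psi)$ is supported in $S_h$. By (2), (7) and (9),
$$\langle\psi,U\psi'\rangle\le C\|\psi\|_h\|\psi'\|_h\le CAe^{-2h}.$$
The two bounds are incompatible.

**Step 4: resampling.** The site $\zeta$ was fixed once the frozen values were given. Sample the remaining variables to obtain $\omega$. Obtain $\omega'$ from $\omega$ by resampling $\omega_\zeta$ independently.

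With probability at least $\gamma$ we have $\omega'_\zeta-\omega_\zeta\ge1/3$. By Step 3, in that case either $\omega\notin\mathcal S$, or $\omega'\notin\mathcal S$, or $\zeta$ is not stable for $\omega$. Stability of $\zeta$ involves no frozen variable. So Lemma 4 gives
$$\gamma\le2\,\mathbb P(\mathcal S^c\mid\text{frozen values})+\gamma/2.$$
This holds for every choice of the frozen values, so no measurable selection is needed. ∎

## 5. The Wegner estimate

For $x\in\mathbb Z^d$, put
$$\Gamma_x(E)=\inf\big\{\|(H_\omega-E)f\|:f\in C_c^\infty(B(x,L)),\ \|f\|=1\big\}.$$
This function is $1$-Lipschitz in $E$. Let $\mathcal G_x(E)$ be the event that $B(x,2L)$ contains at most $N$ points that are $(k,E)$-bad.

**Proposition 7.** *For every $E\in I$,*
$$\mathbb P\big(\mathcal G_x(E)\cap\{\Gamma_x(E)<2e^{-D}\}\big)\le e^{-2\ell}.$$

*Proof.* **Enclosing the bad points.** To each $Y\subset\mathbb Z^d\cap B(x,2L)$ with $|Y|\le N$ we attach a fixed family of balls. Start with the balls $B(y,r)$, $y\in Y$. Whenever two balls intersect, replace them by a ball that contains both and whose radius is the sum of their radii. We end with at most $N$ disjoint balls, of radii in $[r,R]$, and each $B(y,r)$ lies in one of them. Let $\mathcal B(Y)$ consist of those that meet $B(x,L)$. They lie in $B(x,3L/2)$.

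Assume that the event in the proposition occurs, and let $Y$ be the set of bad points in $B(x,2L)$. Every point of $Y$ is at distance at least $r$ from the boundary of every $B\in\mathcal B(Y)$. Hence the outermost $Jh+2$ layers of width $2\ell$ in each such ball are good. The set
$$O=B(x,L)\setminus\bigcup_{B\in\mathcal B(Y)}(B\setminus\operatorname{out}B)$$
is at distance at least $r-2\ell$ from $Y$, so it is also good.

**A resonance produces a decaying solution.** Take $f\in C_c^\infty(B(x,L))$ with $\|f\|=1$ and $\|Pf\|<2e^{-D}$. For $B\in\mathcal B(Y)$, disjointness of the balls gives $\|f\|_{\operatorname{out}B}\le\|f\|_O$. Cutting $f$ off inside $\operatorname{out}B$, and using (2) and Lemma 2(a), we get
$$\|f\|_{B\setminus\operatorname{out}B}\le e^{CR^{4/3}}\big(\|Pf\|+\|f\|_O\big).$$
Summing over $B$ gives $1\le e^{D/3}(\|Pf\|+\|f\|_O)$. Hence $\|f\|_O\ge e^{-D/2}$.

By (4),
$$\|f\|_O\le2Ae^{-D}+\varepsilon\|f\|_O+\varepsilon\sum_{B\in\mathcal B(Y)}\|f\|_{\operatorname{in}B}.$$
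The first two terms on the right add up to at most $\frac12\|f\|_O$, and $N\varepsilon\le1/8$. So some $B\in\mathcal B(Y)$ has $\|f\|_{\operatorname{in}B}\ge4\|f\|_O$.

Lemma 2(a) gives $v$ with $Pv=Pf$ in $B$ and $\|v\|_B\le2e^{CR^{4/3}-D}\le\|f\|_O$. Then $\psi=f-v$ is a solution in $B$, and
$$\|\psi\|_{\operatorname{out}B}\le2\|f\|_O<3\|f\|_O\le\|\psi\|_{\operatorname{in}B}.$$
Thus $n(B)\ge1$.

**Decaying solutions are unlikely.** Write this ball as $B=B_{Jh}$ in the notation of §4. The radius of $B_0$ is at least $\ell Jh$, and the layers $S_{-1},\dots,S_{Jh}$ are good. By Lemma 5,
$$CN\ge n(B_0)\ge n(B_h)\ge n(B_{2h})\ge\dots\ge n(B_{Jh})\ge1.$$
For $1\le j\le J$, let $\mathcal S_j$ be the event of Lemma 6 for the balls $B_{(j-1)h},\dots,B_{jh}$. We have shown that all but at most $CN$ of the events $\mathcal S_j$ occur.

Now fix a deterministic set $Y$, a ball $B\in\mathcal B(Y)$, and a set of $J'$ indices $j$. The events $\mathcal S_1,\dots,\mathcal S_{j-1}$ are determined by the sites in $B_{(j-1)h+1}$. These are exactly the sites on which Lemma 6 conditions when it is applied to $\mathcal S_j$. Hence the $J'$ chosen events all occur with probability at most $(1-\gamma/4)^{J'}$.

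A union bound over $Y$, $B$ and the exceptional indices bounds the probability in the proposition by
$$(CL^d)^N\cdot N\cdot J^{CN}(1-\gamma/4)^{J-CN}\le\exp(CN\log\ell-cJ).$$
Since $J=\ell N$, this is at most $e^{-2\ell}$. ∎

## 6. The induction

**Lemma 8.** *If $\mathcal G_x(E)$ occurs and $\Gamma_x(E)\ge e^{-D}$, then $x$ is $(k+1,E)$-good.*

*Proof.* We may take $x=0$. Let $B=B(0,L)$ and $\psi\in\mathcal H(B)$. Put
$$F=\|P\psi\|_B,\qquad a(z)=\|\psi\|_{Q_z\cap B}\quad(z\in\mathbb Z^d),\qquad s=\ell D,\qquad t=5Ns.$$

Let $|z|\le L-t$. If $z$ is good, (3) gives
$$a(z)\le e^{2D}F+C\ell^{d/2}e^{-m_k\ell}\max_{|z'-z|\le\ell+\sqrt d}a(z').\tag{11}$$

Suppose instead that $z$ is bad. One of the annuli $\{4js\le|\cdot-z|<4(j+1)s\}$, $0\le j\le N$, contains no bad point. Let $Z$ be the $2$-neighbourhood of its middle sphere, so that $Z^s$ is good. Cut $\psi$ off across that sphere. The hypothesis on $\Gamma_0(E)$, which extends by density to compactly supported $H^2$ functions, together with (2) gives
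$$a(z)\le Ce^D(F+\|\psi\|_Z).$$
By (5), $\|\psi\|_Z\le2AF+e^{-2D}\|\psi\|_{Z^s}$. Hence
$$a(z)\le e^{2D}F+\tfrac12\max_{|z'-z|\le t}a(z').\tag{12}$$

We combine (11) and (12) by a maximum principle. Let $\varrho(z)$ be the Lebesgue measure of
$$[0,|z|]\setminus\bigcup_{y\in B\text{ bad}}\big[\,|y|-t,\ |y|+t\,\big].$$
The function $\varrho$ is $1$-Lipschitz. It is constant within distance $t$ of each bad point of $B$, and $\varrho(z)\ge|z|-2Nt$.

Put $m'=m_k-\frac12\ell^{-1/2}$ and $b(z)=e^{-m'\varrho(z)}a(z)$. Let $z$ maximize $b$ over $\mathbb Z^d$.

- If $|z|\le L-t$, then (11) or (12) gives $b(z)\le e^{2D}F+\frac12b(z)$. In the case of (11) we use $C\ell^{d/2}e^{-\sqrt\ell/2}\le\frac12$.
- If $|z|>L-t$, then $b(z)\le e^{-m'(L-3Nt)}\|\psi\|_B$.

Since $a(0)=b(0)\le b(z)$, in both cases
$$\|\psi\|_{Q_0}\le2e^{2D}F+e^{-m'(L-3Nt)}\|\psi\|_B.$$
Now $2e^{2D}\le e^{\sqrt L}$. Also $3Nt=15\ell^{6d+26}\le L/\ell$, so $m'(L-3Nt)\ge m_{k+1}L$. This is (3) at scale $k+1$. ∎

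**Proposition 9.** *(H$_k$) holds for all $k$.*

*Proof.* Lemma 3 gives (H$_0$). Assume (H$_0$), …, (H$_k$), and note that $p_{k+1}=e^{-\ell}$.

Let $\mathcal G_x=\bigcap_{E\in I}\mathcal G_x(E)$. If $\mathcal G_x$ fails, then $B(x,2L)$ contains more than $\ell^{d+2}$ points that are bad at a common energy. Among them we can choose $4\ell$ points at mutual distances at least $10\ell$, and group them into $2\ell$ pairs. For fixed points, the events in (H$_k$) for different pairs are independent. Hence
$$\mathbb P(\mathcal G_x^c)\le(CL^{2d}p_k)^{2\ell}\le e^{-2\ell}.$$
By Lemma 8 and Proposition 7, $x$ is therefore $(k+1,E)$-bad with probability at most $2e^{-2\ell}\le p_{k+1}$.

Now let $|x-y|\ge10L$. Suppose that $\mathcal G_x\cap\mathcal G_y$ occurs, and that $x$ and $y$ are both $(k+1,E)$-bad for some $E\in I$. By Lemma 8, $\Gamma_x(E)<e^{-D}$ and $\Gamma_y(E)<e^{-D}$.

The second inequality gives a Dirichlet eigenvalue $\lambda\in[0,2]$ of $H_\omega$ on $B(y,L)$ with $|\lambda-E|<e^{-D}$. Put $E'=\min\{\lambda,E_0\}\in I$. Then $|E'-E|<e^{-D}$. So $\Gamma_x(E')<2e^{-D}$, and $\mathcal G_x(E')$ occurs.

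There are at most $CL^d$ Dirichlet eigenvalues in $[0,2]$, and they depend only on the sites in $B(y,2L)$. The event in Proposition 7 depends only on the sites in $B(x,3L)$. We condition on the former sites and apply Proposition 7 at each possible $E'$. The probability for the pair $x,y$ is thus at most
$$2e^{-2\ell}+CL^de^{-2\ell}\le p_{k+1}.\qquad∎$$

## 7. Proof of the Theorem

The scale $L_0$ is now fixed. Put $\xi=1/(2\alpha^2)$ and $M=m/40000$. For large $t$, define $k=k(t)$ by $2L_k\le t<2L_{k+1}$. Then
$$p_k\le\exp\big(-(t/2)^{2\xi}\big).\tag{13}$$
Inequality (5) extends to complex $\psi$, by applying it to the real and imaginary parts and using Minkowski's inequality.

**Proof of (B).** Let $L$ be any large number, $t=L/4000$ and $k=k(t)$. Put
$$X=\Lambda_1(x_0),\qquad Y=\Lambda_{2L+1}(x_0)\setminus\overline{\Lambda_{L-1}(x_0)}.$$
Let $\mathcal U_{L,x_0}$ be the event that, for every $E\in I$, at least one of $X^t$ and $Y^t$ is $(k,E)$-good.

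This event depends only on the sites within distance $3t$ of $X\cup Y$, and these lie in $\Lambda_{1001L/500}(x_0)$. Lattice points whose cubes meet $X^t$ and $Y^t$ respectively are at distance at least $L/3\ge10L_k$. By (H$_k$) and (13),
$$\mathbb P(\mathcal U_{L,x_0}^c)\le CL^{2d}p_k\le e^{-L^\xi}.$$

Let $\omega\in\mathcal U_{L,x_0}$ and $E\in I$. Choose $S\in\{X,Y\}$ with $S^t$ good. By (5), every generalized eigenfunction $\psi$ at energy $E$ satisfies
$$\|\psi\|_S\le e^{-mt/8}\|\psi\|_{S^t}\le e^{-mL/32000}(2L)^\nu\,\|\langle\cdot-x_0\rangle^{-\nu}\psi\|.$$
For large $L$ the prefactor is at most $e^{-ML}$, which proves the alternative. Both $W_{\omega,x_0}(E)$ and $W_{\omega,x_0,L}(E)$ are always at most $(2L)^\nu$, so the product bound follows.

**Proof of (A).** Write $E_2-E_1=e^{-t}$. It suffices to treat large $t$, since the remaining values are covered by enlarging $C_0$. Let $k=k(t)$, $S=\Lambda_q(0)$ and $\Pi=1_{(E_1,E_2]}(H_\omega)$. Then
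$$\mathcal N(E_2)-\mathcal N(E_1)=q^{-d}\,\mathbb E\|1_S\Pi\|_{\rm HS}^2.$$
For every bounded measurable $Z$, the heat kernel bound gives
$$\|1_Z\Pi\|^2_{\rm HS}\le e^2\|1_Ze^{-H_\omega}\|^2_{\rm HS}\le C|Z|.$$

By (H$_k$), the set $S^t$ is $(k,E_1)$-good outside an event of probability at most $Ct^dp_k$. When it is good, apply (5) to each vector of an orthonormal basis of $\operatorname{Ran}\Pi$ and sum in squares. Since $\|(H_\omega-E_1)\Pi\|\le e^{-t}$, we get
$$\|1_S\Pi\|_{\rm HS}\le2A\|1_{S^t}\Pi\,(H_\omega-E_1)\Pi\|_{\rm HS}+e^{-mt/8}\|1_{S^t}\Pi\|_{\rm HS}\le Ct^{d/2}\big(e^{2\sqrt t-t}+e^{-mt/8}\big).$$
With (13), this gives
$$\mathcal N(E_2)-\mathcal N(E_1)\le Ct^d\big(e^{-mt/4}+p_k\big)\le e^{-t^\xi}$$
for large $t$. ∎
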